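# The maximum of two-dimensional random surfaces with arbitrary convex potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional gradient field in a box with zero boundary condition and an arbitrary even convex potential $V$. The potential need not be smooth or uniformly convex, and it may take the value $+\infty$. We determine the leading order of the maximum and the dimension of the high points. The answer depends only on the effective stiffness $g$ and on the slope $\beta$ of $V$ at infinity. If $2\beta\sqrt g\ge1$, the maximum is $(2\sqrt g+o(1))\log N$, as for the Gaussian free field. This covers all superlinear potentials, and in particular uniformly random real Lipschitz functions. If $2\beta\sqrt g<1$, the maximum is strictly larger and equals $(2\beta g+1/(2\beta)+o(1))\log N$. We show that the continuous solid-on-solid model belongs to the second regime.

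## 1. Introduction

### 1.1. Model

Throughout the paper, $V:\mathbb R\to[0,\infty]$ is even and convex, vanishes at $0$, is finite near $0$, and is not identically zero. Put
$$\beta=\lim_{\eta\to\infty}V(\eta)/\eta\in(0,\infty],\qquad \rho=\sup\{\eta:V(\eta)<\infty\}\in(0,\infty].$$
Let $\Lambda_N=[-N,N]^2\cap\mathbb Z^2$ and $D=D_N=(-N,N)^2\cap\mathbb Z^2$. We study the measure
$$d\mu_N\propto e^{-H(\phi)}\prod_{x\in D}d\phi(x),\qquad H(\phi)=\sum_eV(\nabla\phi(e)),\qquad \phi=0\text{ off }D,$$
where the sum runs over the edges of $\mathbb Z^2$. Examples are $V(\eta)=|\eta|^p$ with $p\ge1$, and the *hammock potential*, which equals $0$ on $[-1,1]$ and $\infty$ elsewhere. For the latter, $\phi$ is a uniformly random Lipschitz function.

### 1.2. Results

Given $g>0$, define
$$I(a)=\sup_{0<s<4\beta}\Big(sa-\frac{gs^2}2\Big)=\begin{cases}a^2/(2g),&0<a\le4\beta g,\\ 4\beta a-8\beta^2g,&a>4\beta g.\end{cases}$$
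The solution of $I(M)=2$ is
$$M=\begin{cases}2\sqrt g,&2\beta\sqrt g\ge1,\\ 2\beta g+\dfrac1{2\beta},&2\beta\sqrt g<1.\end{cases}$$

**Theorem 1.1.** *There is $g=g(V)\in(0,\infty)$ such that, for every $p<\infty$,*
$$\frac{\max_{x\in D_N}\phi(x)}{\log N}\longrightarrow M\quad\text{in }L^p .$$

The constant $g$ is the usual effective stiffness. By (4.5) below, macroscopic averages of $\phi$ converge to those of the Gaussian free field with covariance $2\pi g(-\Delta)^{-1}$. The same $g$ appears in the next three statements.

**Theorem 1.2.** *For $0<a<M$,*
$$\frac{\log\#\{x\in D_N:\phi(x)\ge a\log N\}}{\log N}\longrightarrow2-I(a)\quad\text{in probability.}$$

**Theorem 1.3.** *For $0<s<4\beta$, uniformly in $x\in D_N$,*
$$\mathbb E\,e^{s\phi(x)}\le N^{gs^2/2+o(1)}.$$
*Consequently $\mathbb P(\phi(x)\ge a\log N)\le N^{-I(a)+o(1)}$ for every $a>0$.*

In the second regime the highest points are single-site spikes, standing on regions of height $4\beta g\log N$. This regime contains a standard model.

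**Theorem 1.4.** *For $V(\eta)=|\eta|$ one has $g\le3/(4\pi)<1/4$. Hence $M=2g+\frac12>2\sqrt g$.*

### 1.3. Historical survey

#### 1.3.1. Gradient fields

For potentials with $0<c_-\le V''\le c_+$, convergence to the Gaussian free field is due to Naddaf and Spencer [17], and to Miller [15] in bounded domains. Andres and Taylor [1] relaxed the upper bound on $V''$. Armstrong and Wu [2] treated $V=|\eta|$, and Buchholz, Cotar and Schweiger [6] treated a class of non-convex potentials. A recent preprint [19] obtains the scaling limit for the hammock potential on the triangular lattice. Variance bounds beyond uniform convexity were proved in [8, 14, 22].

#### 1.3.2. Extrema

For the discrete Gaussian free field, Theorem 1.1 is due to Bolthausen, Deuschel and Giacomin [5], and Theorem 1.2 to Daviaud [9]. Belius and Wu [4] proved both, together with a Gaussian tail bound, when $0<c_-\le V''\le c_+$. Their paper is our starting point. In that class more is known. Wu and Zeitouni [25] proved tightness of the centered maximum along a subsequence, and Schweiger, Wu and Zeitouni [21] proved full tightness when $V''$ is Lipschitz. These works rest on the Brascamp–Lieb inequality and on Miller's coupling, which require uniform convexity.

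For general potentials, including hard-core ones, Miłoś and Peled [16] showed on the torus that the expected maximum is at least of order $\log N$, and they expected this order to be correct. Theorem 1.1 establishes this order in a box for every convex potential and identifies the constant. We know of no earlier determination of the constant for $V=\eta^4$, for $V=|\eta|$, or for the hammock potential.

### 1.4. Proof strategy

We add white noise of variance $1/t$ to the field. However singular $V$ is, the new field has a smooth Hamiltonian, whose Hessian is the Laplacian of a random network with total conductance at most $t$ at each site. This smoothing is familiar from stochastic localization and the Polchinski flow [3, 11].

Section 3 shows that the network has short range and is well connected, which gives a weighted Poincaré inequality. In Section 4 we compute variances. Each value of $t$ gives an exact identity involving a random current, and currents at well separated values of $t$ are almost orthogonal. Their average is therefore nearly deterministic.

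All of this is done under exponential tilts, so we obtain Laplace transforms directly and need no coupling between scales. Section 5 adds the microscopic scales, where $\beta$ enters. Section 6 proves the lower bound by the coarse-grained second moment method of Kistler [12], used also in [4]. The Poincaré inequality then raises the probability to $1-o(1)$.

### 1.5. Open question

Our results concern the leading order only. We expect the correction $-\frac34\sqrt g\log\log N$ of [21] to persist whenever $2\beta\sqrt g>1$. Proving this would require a rate of convergence in Proposition 4.4.

## 2. Tools

We write $|x|$ for the sup norm and $Q_n(x)=\{y:|y-x|\le n\}$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $\ell^2$ over sites or edges. Functions on $D$ are extended by zero. A *flow* is a function on edges, and $\nabla^*$ is the adjoint of $\nabla$ acting on functions on $D$. We write $\partial$ for derivatives with respect to heights, and $\mu=\mu_N$.

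### 2.1. Gaussian smoothing

Let $\phi$ have law $\nu\propto e^{\langle\theta,\phi\rangle}\mu$. Let $B$ be an independent standard Brownian motion in $\mathbb R^D$, and set
$$\psi_t=\phi+B_{1/t},\qquad\mathcal F_t=\sigma(\psi_s:s\le t).$$
Given $\mathcal F_t$, the field $\phi$ has density proportional to $\exp(-H(\phi)+\langle\theta,\phi\rangle-t\|\phi-\psi_t\|^2/2)$. This density is $t$-uniformly log-concave, so its covariance matrix $A_t$ is at most $1/t$. The law of $\psi_t$ is $e^{-H_t}$ with $H_t$ smooth and convex, and
$$J_t:=\partial^2H_t(\psi_t)=t-t^2A_t,\qquad0\le J_t\le t.\tag{2.1}$$

Since $V$ is convex, the conditional density is log-supermodular. It therefore satisfies the FKG inequality, and it increases stochastically with $\psi_t$ and with the boundary values. Both properties persist when some heights are fixed. Raising $\psi_t$ and all boundary values by a constant raises $\phi$ by that constant.

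It follows that, for $S\subset D$, the mean $m_x=\mathbb E[\phi(x)\mid\mathcal F_t,\phi|_S]$ is increasing and $1$-Lipschitz in $\phi|_S$ for the sup norm. Thus $\sum_{y\in S}\phi(y)-m_z$ is increasing in $\phi|_S$, and FKG gives, as in Newman [18],
$$0\le\operatorname{Cov}(m_x,m_z\mid\mathcal F_t)\le\sum_{y\in S}A_t(x,y).\tag{2.2}$$
The middle term equals $A_t(x,z)$ if every path in $D$ from $x$ to $z$ meets $S$. In particular $0\le A_t(x,z)\le A_t(x,x)$.

For $x\in D$, let $\hat x$ be a nearest site outside $D$. Define
$$P_t(x,y)=tA_t(x,y)\ \ (y\in D),\qquad P_t(x,\hat x)=1-t\sum_{y\in D}A_t(x,y),\qquad c_t=tP_t.$$
The number $P_t(x,\hat x)$ is the derivative of $\mathbb E[\phi(x)\mid\mathcal F_t]$ with respect to the common boundary height. It is nonnegative, so $P_t(x,\cdot)$ is a probability. With $\epsilon_y=\frac12$ for $y\in D$ and $\epsilon_y=1$ otherwise,
$$\langle v,J_tv'\rangle=\sum_{x\in D}\sum_y\epsilon_y\,c_t(x,y)(v(y)-v(x))(v'(y)-v'(x)).\tag{2.3}$$

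We apply the Helffer–Sjöstrand representation [10, 17] to the smooth field $\psi_\tau$. For an $\mathbb R^D$-valued function $u$ of $\psi_\tau$, put $\mathcal E(u)=\mathbb E[\|\partial u\|^2+\langle u,J_\tau u\rangle]$. For every Lipschitz $\Phi(\psi_\tau)$ there is $u$ such that
$$\mathcal E(u)=\operatorname{Var}\Phi,\qquad\operatorname{Cov}(\Phi,\Phi')=\mathbb E\langle u,\partial\Phi'\rangle\quad\text{for all Lipschitz }\Phi'(\psi_\tau).\tag{2.4}$$

Let $t<\tau$ and $1/t'=1/t-1/\tau$. Given $\mathcal F_t$, the field $\psi_\tau$ has Hamiltonian $H_\tau+t'\|\cdot-\psi_t\|^2/2$, and $J_t=t'-t'^2\operatorname{Cov}(\psi_\tau\mid\mathcal F_t)$. The variational form of the representation gives, for all $u$ and all $\mathcal F_t$-measurable $v$,
$$\langle v,J_tv\rangle\le\mathbb E\big[\|\partial u\|^2+\langle u,J_\tau u\rangle+t'\|u-v\|^2\,\big|\,\mathcal F_t\big].\tag{2.5}$$
Taking $u=v$ shows that $\mathbb EJ_t$ is nondecreasing in $t$.

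For the random walk form, run the stationary Langevin dynamics of $\psi_\tau$ given $\mathcal F_t$. Let $X$ jump with the resulting rates $c_\tau$ and be absorbed outside $D$. If $T$ is an independent exponential time of rate $t'$, then
$$c_t(x,y)=t'\,\mathbb P_x(X_T=y\mid\mathcal F_t)\ \ (y\in D\setminus\{x\}),\qquad c_t(x,\hat x)=t'\,\mathbb P_x(X_T\notin D\mid\mathcal F_t).\tag{2.6}$$

### 2.2. A product bound

For a square $S$, let $H_S$ be the energy of the edges inside $S$. Let $\pi_S\propto e^{-H_S}$ be the corresponding law of the gradients in $S$. Here heights are taken modulo constants if $S\subset D$, and vanish off $D$ otherwise. For a given side $n$ there are finitely many such laws up to translation. When $S\subset D$ we write $\pi_n$ for the law and $Z_n^{\rm f}$ for its partition function. We write $Z_n^0$ for the partition function of $S$ with zero values on its outer boundary.

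**Lemma 2.1.** *Let $F$ be an even convex function of $m$ heights, and let $h$ be an even log-concave function of all the heights. For $0<\lambda<1$,*
$$\int e^{-\lambda F}h\le\lambda^{-m}e^{(1-\lambda)F(0)}\int e^{-F}h.$$
*In particular, $\mathbb E_\mu e^{(1-\lambda)H_S}\le\lambda^{-|S|}$.*

*Proof.* By Prékopa's theorem we may integrate out the other heights. Then $h(\eta)\le h(\lambda\eta)$ and $F(\lambda\eta)\le\lambda F(\eta)+(1-\lambda)F(0)$. Now change variables. ∎

**Lemma 2.2.** *Let $S_1,\dots,S_k$ be squares of side $n$ at mutual distances at least $2$. Let $\Phi_i\ge0$ be a function of the gradients in $S_i$. Then*
$$\mathbb E_\mu\prod_i\Phi_i\le\prod_iC_n\|\Phi_i\|_{L^2(\pi_{S_i})}.$$
*For squares inside $D$ one can take $C_n^2=C^nZ_n^{\rm f}/Z_n^0$.*

*Proof.* Let $e^{-F_i}$ be the partition function of $S_i$, as a function of the heights on its outer boundary. The function $F_i$ is even and convex. By Cauchy–Schwarz, the integral of $\Phi_i$ against the Gibbs weight in $S_i$ is at most
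$$C\Big(\int e^{-H_{S_i}}\Big)^{1/2}\|\Phi_i\|_{L^2(\pi_{S_i})}\,e^{-F_i/2}.$$
In the first Cauchy–Schwarz factor we discarded the edges leaving $S_i$, except for one that integrates out the additive constant when $S_i\subset D$. Lemma 2.1, applied for one $i$ at a time, replaces $e^{-F_i/2}$ by $e^{-F_i}$ at the cost $2^{4n}e^{F_i(0)/2}$. ∎

Call a family of events *$\delta$-sparse* if any $k$ of them occur together with $\mu$-probability at most $\delta^k$. The union of two such families is $2\sqrt\delta$-sparse.

Lemma 2.2 has the following consequence. Consider events, one for each site, that depend on the gradients and the noise within a fixed distance. If their probabilities are uniformly small when the gradients have law $\pi_S$, then they are $\delta$-sparse with $\delta$ small. For edges that nearly saturate a hard-core constraint, a bound of this kind was proved differently in [7].

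### 2.3. Tilted measures

For each $N$, possibly along a subsequence, we are given a scale $r\le N$ with $r\to\infty$ and a weight $\gamma:\Lambda_N\to(0,\infty)$. We assume that, for a constant $b$,
$$|\log\gamma(x)-\log\gamma(y)|\le b\log\Big(1+\frac{|x-y|}r\Big),\qquad1\le\Gamma:=\sum_x\gamma(x)^2=r^{o(1)}.\tag{2.7}$$
Put $p_x=\gamma(x)^2/\Gamma$. Then $p_x\le Cr^{-2}$, and the $p$-mass within any fixed distance of the boundary tends to zero.

We call $\nu\propto e^{\langle\theta,\phi\rangle}\mu$ *admissible* if, for some $1\le K=r^{o(1)}$,
$$\|\theta\|_\infty\le b,\qquad\sum_xp_x|\theta(x)|\to0,\qquad\mathbb E_\mu(d\nu/d\mu)^{1+1/K}\le e^K.\tag{2.8}$$
For random variables indexed by sites, write
$$\overline{\mathbb E}\,Y=\sum_xp_x\mathbb E_\nu Y_x,\qquad\|Y\|_q=(\overline{\mathbb E}|Y|^q)^{1/q}.$$
An edge $\{x,x+e_i\}$ is indexed by $x$, and we sum over $i$. Shifting the index by $z$ changes $\overline{\mathbb E}|Y|$ by at most a factor $(1+|z|/r)^{2b}$.

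Until the end of Section 4, $\nu$ is admissible. Inequalities are asserted for all sufficiently large $N$, and constants depend only on $V$, $b$ and the indicated exponents. Since the sequences are arbitrary, the conclusions are uniform over families that satisfy the assumptions uniformly.

**Lemma 2.3.** *Suppose that $\mu(\bigcap_{x\in A}E_x)\le\delta^{|A|}$ whenever the points of $A$ are at mutual distances at least $\ell$. Then*
$$\overline{\mathbb E}\,1_E\le2\delta+C\ell^2K^2r^{-2}.$$
*If events $E^{(n)}$ satisfy the hypothesis with $\delta=Ce^{-n}$ and $\ell=Cn$ for every $n\ge1$, then $\overline{\mathbb E}\,1_{E^{(n)}}\le C_qn^{-q}$ for all $n$ and $q$.*

*Proof.* Split the sites into at most $C\ell^2$ classes, each $\ell$-separated. Hölder's inequality gives $\mathbb E_\mu\exp(\lambda\sum p_x1_{E_x})\le e^{2\delta\lambda}$ for $\lambda=cr^2/\ell^2$. By (2.8) the relative entropy of $\nu$ with respect to $\mu$ is at most $K^2$. The entropy inequality now gives the first claim, and hence the second for $n\le K^3$. For $n>K^3$, use $\nu(E)\le e^K\mu(E)^{1/(K+1)}$. ∎

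The second claim applies to the events $\{|\nabla\phi(e)|>Cn\}$, so $\|\nabla\phi\|_q\le C_q$. By counting lattice animals, it also applies to the following event, for a $\delta$-sparse family with $\delta$ small:

(2.9) *there is a $*$-connected set of $n$ indices, containing the one at $x$, on which at least a quarter of the events occur.*

The indices here may be edges, or blocks of a fixed size.

### 2.4. The infinite-volume state

For a translation-invariant law $\lambda$ of a gradient field on $\mathbb Z^2$, let $\lambda_n$ be its restriction to a square of side $n$. The specific free energy is
$$\mathrm{SFE}(\lambda)=\lim_{n\to\infty}n^{-2}\big(\mathrm{Ent}(\lambda_n\mid\pi_n)-\log Z_n^{\rm f}\big).$$

**Theorem 2.4** (Sheffield [23]). *The limit exists, and $\mathrm{SFE}$ has exactly one minimizer $\mu_\infty$. It is an extremal gradient Gibbs measure.*

This combines results of Chapters 2, 3 and 8 of [23], valid for convex nearest-neighbor potentials with values in $[0,\infty]$. The free energy is the average of the free energies of the ergodic components. The surface tension is strictly convex near $0$, and here it is even, so minimizers have slope zero. For real heights, the ergodic minimizer of that slope is unique and extremal.

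**Lemma 2.5.** *If $F$ is a bounded measurable local function of the gradients and $F_x$ is its translate, then $\overline{\mathbb E}F\to\mu_\infty(F)$.*

*Proof.* For an event $E$ in a square of side $n$, Lemmas 2.2 and 2.3 give $\overline{\mathbb E}\,1_E\le2C_n\pi_n(E)^{1/2}+o(1)$, uniformly in $E$. So the field seen from a point with law $p$ has subsequential limits $\lambda$, and the convergence extends to bounded measurable local functions.

By (2.7), each limit $\lambda$ is translation invariant. It satisfies $\lambda_n(E)\le2C_n\pi_n(E)^{1/2}$. Hence $\lambda_n(d\lambda_n/d\pi_n>s)\le4C_n^2/s$, and $\mathrm{Ent}(\lambda_n\mid\pi_n)\le C+2\log C_n$.

A partition function is an even log-concave function of the boundary values, so it is largest at zero. Integrating over the outermost ring of the square gives $Z_n^{\rm f}\le C^nZ_{n-2}^0$. Since $\log Z_n^0\ge-Cn^2$, there are infinitely many $n$ with $Z_{n-2}^0\le e^{C'n}Z_n^0$. For these $n$, $\mathrm{Ent}(\lambda_n\mid\pi_n)=O(n)$. Relative entropy is nonnegative, so $\lambda$ minimizes $\mathrm{SFE}$. ∎

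## 3. Effective conductances

### 3.1. Range

**Lemma 3.1.** *There is $\tau=\tau(V)\ge2$ such that $\overline{\mathbb E}\sum_yc_\tau(x,y)|y-x|^q\le C_q$ for all $q$.*

*Proof.* We use cluster swapping [23]. Fix a small $\delta$. Call an edge *rough* if
$$\max_\pm V(\nabla\phi(e)\pm3\varepsilon)>V(\nabla\phi(e))+\delta,$$
or if $|\psi_\tau-\phi|>\varepsilon$ at one of its endpoints. Taking $\varepsilon$ small and then $\tau$ large makes the rough edges $\delta$-sparse.

Fix $x\in D$, $n\ge1$ and $0<\lambda\le\varepsilon/n$. We treat two cases together:

- (a) $y\in D$ and $|y-x|=n$. Put $\chi=1_{\{y\}}$ and $\iota=0$.
- (b) $Q_n(x)\subset D$. Put $\chi=-1_{Q_n(x)}$ and $\iota=1$.

Given $\psi_\tau$, sample $\phi$ from its conditional law. Independently, sample $\phi'$ from the same law with $\psi_\tau$ replaced by $\psi_\tau+\lambda\chi$, and set $\phi''=\phi'+\lambda\iota$. The fields $\phi$ and $\phi''$ have the same one-site weights in $Q_{n-1}(x)$.

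For $e=\{z,z'\}$ put
$$W_e=e^{-V(\nabla\phi(e))-V(\nabla\phi''(e))},\qquad\tilde W_e=e^{-V(\phi(z)-\phi''(z'))-V(\phi''(z)-\phi(z'))}.$$
Let $U_e$ be uniform on $[0,W_e]$, independently for each edge, and call $e$ *open* if $U_e>\tilde W_e$. In case (a), edges to sites outside $D$ are closed. Let $\mathcal O$ be the event that the open cluster of $x$ reaches distance $n$.

Outside $\mathcal O$, exchange $\phi$ and $\phi''$ on this cluster. The exchange swaps $W_e$ and $\tilde W_e$ on the boundary edges of the cluster and leaves them unchanged elsewhere. It therefore preserves the cluster and the joint law of $(\phi,\phi'',U)$. Hence
$$\mathbb E[\phi''(x)-\phi(x)\mid\psi_\tau]=\mathbb E[(\phi''(x)-\phi(x))1_{\mathcal O}\mid\psi_\tau].\tag{3.1}$$
By uniform log-concavity and Taylor's formula, the left side is $\lambda P_\tau(x,y)+O(\lambda^2)$ in case (a). In case (b) it is $\lambda(1-P_\tau(x,Q_n(x)))+O(\lambda^2n^2)$.

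The conditional law of $\phi'$ has a density, bounded in $L^4$, with respect to that of $\phi$. By Hölder's inequality, the right side of (3.1) has mean absolute value at most $C\,\mathbb P_0(\mathcal O)^{1/2}$. Here $\mathbb P_0$ is the law under which $\phi$ and $\phi'$ are identically distributed given $\psi_\tau$.

If $e$ is rough for neither field, then $\tilde W_e\ge e^{-2\delta}W_e$, so $e$ is open with probability at most $2\delta$. On $\mathcal O$ there is an open path of length $n$ from $x$. Either a third of its edges are rough for one of the two fields, or a third are rough for neither. By (2.9) and path counting, $\sum_xp_x\mathbb P_0(\mathcal O)\le C_qn^{-q}$ for every $q$.

Take $\lambda$ to be a large negative power of $n$. Case (a) then bounds the jumps within $D$. Case (b), with $n=|\hat x-x|-1$, bounds the jumps to $\hat x$. ∎

From now on $\tau$ is fixed and $t\le1$, so that $t\le t'\le2t$.

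**Lemma 3.2.** *For all $t\le1$, $\ell\ge1$ and $q$,*
$$\overline{\mathbb E}\,P_t(x,\{y:|y-x|>\ell\})\le C_q(1+\ell/r)^C(t\ell^2)^{-q}.$$

*Proof.* For $q>2$ and a deterministic $f:\mathbb Z^2\to\mathbb R$, the walk in (2.6) satisfies
$$\sum_{x\in D}\mathbb E_x|f(X_s)-f(x)|^q\le C_q(s+s^{q/2})\sum_{x\in D}\mathbb E\sum_yc_\tau(x,y)|f(y)-f(x)|^q.\tag{3.2}$$
To see this, give each absorbing site a mass $m$, and let the walk return from $\hat x$ to $x$ at rate $c_\tau(x,\hat x)/m$. The walk and its environment are then jointly reversible. As in Lyons and Zheng [13], $2(f(X_s)-f(X_0))$ is the difference of a forward and a backward martingale. Apply the Burkholder–Rosenthal inequality to each, then Jensen's inequality and stationarity. The total jump rate from a site of $D$ is at most $\tau$. Letting $m\to\infty$ gives (3.2).

We may assume $\ell\le2N$. Use $f_z=\min(\ell,(2\ell-|\cdot-z|)_+)$ and $s=T$, multiply by $p_z$, and sum over $z$. By (2.7),
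$$\sum_zp_z|f_z(y)-f_z(x)|^q\le C\ell^2(1+\ell/r)^Cp_x|y-x|^{q+C}.$$
When $|y-x|>3\ell$, the same sum is at least $c\ell^{2+q}(1+\ell/r)^{-C}p_x$. Now use Lemma 3.1, (2.6) and $\mathbb E(T+T^{q/2})\le Ct^{-q/2}$. ∎

### 3.2. Good blocks

For an edge joining $x\in D$ to a site outside $D$, write $c_t(e)=c_t(x,\hat x)$.

**Lemma 3.3.** *Let $\delta>0$. There are $c_0>0$, a tiling of $\mathbb Z^2$ by square blocks of fixed size, and a $\delta$-sparse family of events "the block is bad", with the following property. If a block satisfies $\mathbb P(\text{bad}\mid\mathcal F_t)\le\frac12$, then $c_t(e)\ge c_0t^2/2$ for every edge touching both the block and $D$.*

*Proof.* Let $e=\{x,y\}$ with $x\in D$. Condition on $\psi_\tau$ and on all free heights other than those at $x$ and $y$.

- If $y\in D$, let $\xi_e$ be the conditional covariance of $\phi(x)$ and $\phi(y)$.
- If $y\notin D$, let $\xi_e$ be the lower right derivative, at $0$, of the conditional mean of $\phi(x)$ with respect to the boundary height.

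Given $\mathcal F_t$, the pair $(\phi,\psi_\tau)$ is again log-supermodular. In the first case FKG gives $A_t(x,y)\ge\mathbb E[\xi_e\mid\mathcal F_t]$. In the second, a monotone coupling of the boundary heights $0$ and $\lambda\downarrow0$, together with Fatou's lemma, gives $P_t(x,\hat x)\ge\mathbb E[\xi_e\mid\mathcal F_t]$. In both cases
$$c_t(e)\ge t^2\,\mathbb E[\xi_e\mid\mathcal F_t].\tag{3.3}$$

*Step 1: positivity near flat configurations.* Suppose $y\in D$ and all heights adjacent to $\{x,y\}$ are nearly equal. The density of $(\phi(x),\phi(y))$ has the form $f_1(\eta)f_2(\eta')e^{-V(\eta-\eta')}$, and it is not a product. Indeed, if $\rho<\infty$ its support is not a rectangle, and if $\rho=\infty$ then $V$ is not affine. A positively associated pair with zero covariance is independent, so $\xi_e>0$.

Suppose instead that $y\notin D$ and that the free neighbors of $x$ have small positive heights. Raising the boundary by $\lambda$ multiplies the density of $\phi(x)$ by $e^{k(V(\eta)-V(\eta-\lambda))}$ with $k\in\{1,2\}$, an increasing function of $\eta$. Hence $\xi_e$ is at least the covariance of $\phi(x)$ with $V'(\phi(x))$, where $V'$ is frozen outside any compact subinterval of the support. For a suitable subinterval this is positive, unless $V=0$ on $(-\rho,\rho)$. In that case the upper end of the support moves at unit speed, and again $\xi_e>0$.

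*Step 2: flat configurations are reachable.* Fix a large $L$ and put
$$\kappa_e=\mathbb E[\xi_e\mid\psi_\tau,\ \phi\text{ off }Q_{L^2}(x)].$$
If $\rho=\infty$, Step 1 gives $\kappa_e>0$, and we let $\mathcal S_x$ be the sure event. If $\rho<\infty$, let $\mathcal S_x$ be the event that, on every lattice geodesic from $x$ of length $L$ or $L^2$, at least half of the edges satisfy $|\nabla\phi|\le\rho(1-10/L)$.

Assume $\mathcal S_x$. Put $c=\phi(x)$ if the graph distance from $x$ to $D^c$ is at least $L$, and $c=0$ otherwise. In either case $|c-\phi(x)|\le\rho L$. Truncate $\phi(z)$ to the interval with endpoints $c\pm\rho'(|z-x|_1-2)_+$, where $\rho'<\rho$ is close to $\rho$. By $\mathcal S_x$, this changes no height on the outer boundary of $Q_{L^2}(x)$, and no height of the square outside $D$. The new configuration is flat near $e$, and its gradients lie strictly inside $(-\rho,\rho)$. By Step 1, $\kappa_e>0$ almost surely on $\mathcal S_x$.

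*Step 3: sparseness.* Take blocks of side $L^2$. Call a block bad if $\kappa_e\le c_0$ for some edge touching both the block and $D$. The edges with $|\nabla\phi|>\rho(1-10/L)$ are $\delta_L$-sparse, with $\delta_L\to0$. By path counting, the blocks near which some $\mathcal S_x$ fails are as sparse as we wish, once $L$ is large.

Now fix $L$. The events $\mathcal S_x\cap\{\kappa_e\le c_0\}$ are local, and their probabilities under the laws $\pi_S$ tend to zero with $c_0$. This is uniform in $\theta$, because $\theta$ enters $\kappa_e$ only as a bounded shift of the Gaussian noise. So the bad blocks are $\delta$-sparse for small $c_0$. The last assertion follows from (3.3). ∎

Fix $\delta$ small enough for (2.9). Call a block *$t$-bad* if $\mathbb P(\text{bad}\mid\mathcal F_t)>\frac12$, and *$t$-good* otherwise. If $n$ given blocks are $t$-bad, then with conditional probability at least $\frac13$ a quarter of them are bad. So the event that the block of $x$ lies in a $*$-connected set of $n$ blocks, all $t$-bad, has $\overline{\mathbb E}$-probability at most $C_qn^{-q}$, uniformly in $t$.

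### 3.3. A weighted Poincaré inequality

**Proposition 3.4.** *There are random weights $w_e\ge1$ with $\|w\|_q\le C_q$ for all $q$, such that for every $u$,*
$$\mathbb E\sum_e\frac{(\nabla u(e))^2}{w_e}\le C\,\mathcal E(u).\tag{3.4}$$
*Consequently, if $\Phi(\psi_\tau)$ is Lipschitz and $\partial\Phi=\nabla^*j$ for a random flow $j$, then*
$$\operatorname{Var}\Phi\le C\,\mathbb E\sum_ew_ej(e)^2.\tag{3.5}$$

*Proof.* Let $t$ be small, $n=\lceil t^{-1/10}\rceil$, and let $e=\{x,y\}$ touch $D$. Let $\mathcal A_{e,t}\in\mathcal F_t$ be the event that the following hold:

1. No $*$-connected set of $n$ blocks, all $t$-bad, meets $Q_{3/t}(x)$.
2. $\operatorname{Var}(\nabla\phi(e)\mid\mathcal F_t)\le t^{-1/2}/4$.
3. $P_t(z,\{z':|z'-z|>1/t\})\le\frac14$ for $z\in\{x,y\}\cap D$.

By Section 3.2, the moment bounds on $\nabla\phi$, and Lemma 3.2, the complement of $\mathcal A_{e,t}$ has $\overline{\mathbb E}$-probability at most $C_qt^q$ for every $q$.

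Call two sites *linked* if the conductance between them is at least $ct^4$. Identify all sites outside $D$ with one point. We claim that on $\mathcal A_{e,t}$ the sites $x$ and $y$ are joined by a chain of links whose free sites lie in $Q_{3/t}(x)$.

If $A_t(x,x)\ge t^{-1/2}$, then condition 2 forces $y\in D$ and $A_t(x,y)\ge t^{-1/2}/2$. So $x$ and $y$ are linked. The same holds with $x$ and $y$ exchanged, so assume that both variances are below $t^{-1/2}$.

By condition 1 and planar duality, a circuit of $t$-good blocks surrounds $e$ within distance $Cn$. All its sites are joined by links. If $D^c$ is within distance $1/t$ of $e$, a good crossing of a strip of width $n$ blocks also joins the circuit to $D^c$. It therefore suffices to link each free endpoint of $e$ to the circuit, or to a site of $D^c$ within distance $1/t$.

Consider the endpoint $x$. Let $S$ be the set enclosed by the circuit, and let $\partial S$ be its outer boundary. Since $A_t(x,z)\le A_t(x,x)$, we have $P_t(x,S\cap D)\le Cn^2t^{1/2}\le\frac14$. By condition 3, either $P_t(x,\hat x)\ge\frac14$ with $|\hat x-x|\le1/t$, and we are done, or
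$$\frac1{4t}\le\sum_{z\in D\cap Q_{1/t}(x)\setminus S}A_t(x,z)\le Ct^{-2}\sum_{z\in\partial S\cap D}A_t(x,z).$$
The second inequality is (2.2). Since $|\partial S|\le1/t$, some $z\in\partial S$ has $c_t(x,z)\ge ct^4$. This proves the claim.

By the claim, Cauchy–Schwarz and (2.3), there is $C_1\ge1$ such that for every $v$,
$$\sum_e1_{\mathcal A_{e,t}}(\nabla v(e))^2\le Ct^{-C_1}\langle v,J_tv\rangle.$$
Take $v=\mathbb E[u\mid\mathcal F_t]$. The conditional law of $\psi_\tau$ is $t'$-uniformly log-concave, so $t'\,\mathbb E\|u-v\|^2\le\mathcal E(u)$. Then (2.5) gives $\mathbb E\langle v,J_tv\rangle\le2\mathcal E(u)$. Therefore
$$\mathbb E\sum_e1_{\mathcal A_{e,t}}(\nabla u(e))^2\le Ct^{-C_1}\mathcal E(u).$$
Let $t_k=2^{-k}t_0$ with $t_0$ small. Set $w_e=t_k^{-C_1-1}$, where $k$ is the first index for which $\mathcal A_{e,t_k}$ occurs. These weights have the stated moments, and summing over $k$ gives (3.4).

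Finally, (2.4) gives $\operatorname{Var}\Phi=\mathbb E\langle\nabla u,j\rangle$ with $\mathcal E(u)=\operatorname{Var}\Phi$. So (3.5) follows from (3.4) and Cauchy–Schwarz. ∎

**Corollary 3.5.** *If $f$ is a deterministic flow with $|f|\le\gamma$, then $\log\mathbb E_\mu e^{s\langle f,\nabla\phi\rangle}\le Cs^2\Gamma$ for $|s|\le1$.*

*Proof.* Call the left side $\Psi(s)$. It is even, and it is finite on $[-2,2]$ because $\|f\|_\infty\to0$. Along any sequence $s_N$ for which the tilt is admissible, (3.5) gives $\Psi''(s_N)\le C_0\Gamma$, since adding independent noise only increases the variance.

Suppose that along a subsequence there is a first $s_N\in[0,1]$ with $\Psi''(s_N)\ge2C_0\Gamma$. The value $s_N=0$ is excluded because $\mu$ is admissible. So $\Psi$, $\Psi'$ and $\Psi''$ are $O(\Gamma)$ at $s_N$. Under the tilt, $\langle f,\nabla\phi\rangle$ is log-concave, and so it has exponential tails on the scale of its standard deviation. Thus $\Psi(s_N+c/\sqrt\Gamma)=O(\Gamma)$, and the tilt is admissible with $K=C\Gamma$. This is a contradiction. ∎

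## 4. Variances under tilted measures

### 4.1. Local equilibrium

**Lemma 4.1.** *Let $F$ be a bounded local function of $\nabla\phi$ and $B_{1/t}$. Let $\bar F$ be its mean when $\nabla\phi$ has law $\mu_\infty$. Then*
$$\lim_{s\downarrow0}\limsup_N\big\|\mathbb E[F_x\mid\mathcal F_s]-\bar F\big\|_1=0.$$

*Proof.* Let $S$ be a large square centered at $x$. By (2.8), the local field $\theta$ tends to zero in $p$-probability. So $\mathbb E[F_x\mid\phi\text{ off }S]$ differs by $o(1)$ in $\|\cdot\|_1$ from the Gibbs average without field, which is a bounded local function. By Lemma 2.5 and the extremality of $\mu_\infty$, this average is close to $\bar F$ in $\|\cdot\|_1$ when $S$ is large.

Fix such an $S$ and a site $y$ on its outer boundary. On $S$, replace $\psi_s$ by $\phi(y)+B_{1/s}-B_{1/t}$. This changes the joint law of $(\phi,B_{1/t},\psi_s)$ in total variation by at most $C\sqrt s\,\mathbb E\|\psi_t-\phi(y)\|_{\ell^2(S)}$. The $p$-average of this quantity is $O(\sqrt s)$. After the replacement, $\psi_s$ carries no information about $F_x$ beyond that in $\phi$ off $S$. The lemma follows from the identity $\mathbb E|\mathbb E[Y\mid\mathcal G]|=\sup\mathbb E[YY']$, where the supremum is over $\mathcal G$-measurable $Y'$ with $|Y'|\le1$. ∎

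**Lemma 4.2.** *For $t\le1$ and $z\ne0$ there is a constant $\bar c_t(z)$, depending only on $V$, $t$ and $z$, such that*
$$\lim_{s\downarrow0}\limsup_N\big\|\mathbb E[c_t(x,x+z)\mid\mathcal F_s]-\bar c_t(z)\big\|_1=0.$$
*The function $\bar c_t$ is invariant under the lattice symmetries.*

*Proof.* Let $A^\ell$ be the covariance of $\phi(x)$ and $\phi(x+z)$ given $\mathcal F_t$ and $\phi$ off $Q_\ell(x)$. By the law of total covariance, Cauchy–Schwarz and (2.2),
$$|A_t(x,x+z)-\mathbb E[A^\ell\mid\mathcal F_t]|\le t^{-1}P_t(x,\{y:|y-x|>\ell\})^{1/2}.$$
By Lemma 3.2, this is small in $\|\cdot\|_1$ for large $\ell$. Up to a vanishing dependence on $\theta$, the variable $A^\ell$ is a bounded local function of $\nabla\phi$ and $B_{1/t}$. Apply Lemma 4.1 and let $\ell\to\infty$. The symmetry follows from the uniqueness of $\mu_\infty$. ∎

Put $\alpha_t=\frac12\sum_z\bar c_t(z)z_1^2$. By Lemma 3.2 these numbers are bounded uniformly in $t$.

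### 4.2. Currents

Let $G$ be a deterministic function vanishing off $D$, and assume that
$$|\nabla G|\le\gamma,\qquad|\nabla\nabla G|=o(\gamma)\ \text{ uniformly inside }\Lambda_N.\tag{4.1}$$
Let $f_{xy}$ be the unit flow along the path from $x$ to $y$ that moves first horizontally and then vertically. Define
$$j_t=\sum_{x\in D}\sum_y\epsilon_y\,c_t(x,y)(G(y)-G(x))f_{xy}.$$
By (2.3), $\langle v,J_tG\rangle=\langle\nabla v,j_t\rangle$ for every $v$.

**Lemma 4.3.** *For fixed $t\le1$ we have $\|j_t/\gamma\|_q\le C_q$, with $C_q$ independent of $t$. Moreover,*
$$\lim_{s\downarrow0}\limsup_N\Big\|\frac{\mathbb E[j_t\mid\mathcal F_s]-\alpha_t\nabla G}{\gamma}\Big\|_2=0.\tag{4.2}$$

*Proof.* Put $Y_k(x)=\sum_{|y-x|\ge k}c_t(x,y)|G(y)-G(x)|$. Since $P_t(x,\cdot)$ is a probability, Jensen's inequality and Lemma 3.2 give, for any $m$,
$$\|Y_k/\gamma\|_q\le C_{q,m}\sqrt t\,(1+k\sqrt t)^{-m}.$$
A path that uses an edge $e$ has an endpoint in $D$ on the same row or column as $e$. By the symmetry of $c_t$ on $D$, $|j_t(e)|$ is at most a constant times the sum of $Y_{k}(x)$ over these sites $x$, where $k$ is the distance from $x$ to $e$. Minkowski's inequality gives the first claim.

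The same estimate shows that pairs with $|y-x|>\ell$ contribute a negligible amount as $\ell\to\infty$. Edges near the boundary are also negligible. For the remaining terms, replace $G(x+z)-G(x)$ by $z\cdot\nabla G$, using (4.1), and apply Lemma 4.2. If $e$ has direction $i$, then $\sum_xf_{x,x+z}(e)=z_i$. The limit is therefore $\frac12\sum_z\bar c_t(z)(z\cdot\nabla G)z_i=\alpha_t\nabla_iG$. ∎

In particular, $\mathbb E\langle G,J_tG\rangle=\alpha_t\|\nabla G\|^2+o(\Gamma)$. Take $\nu=\mu$, $r=N$, $\gamma=C/N$, and let $G(x)=G_0(x/N)$ with $G_0$ a nonzero smooth function of compact support. Since $\mathbb EJ_t$ is nondecreasing, so is $\alpha_t$. Let $\alpha=\lim_{t\downarrow0}\alpha_t$.

**Proposition 4.4.** *We have $\alpha>0$. If $G$ satisfies (4.1) and $\nu$ is admissible, then*
$$\operatorname{Var}_\nu\langle\nabla G,\nabla\phi\rangle=\alpha^{-1}\|\nabla G\|^2+o(\Gamma).$$

*Proof.* Let $h=\nabla^*\nabla G$ and $\Phi=\langle h,\psi_\tau\rangle$. By (4.1), $\|h\|^2=o(\Gamma)$, so it suffices to compute $\operatorname{Var}\Phi$. Take $u$ as in (2.4). By (3.5),
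$$\mathbb E\langle\nabla u,\nabla G\rangle=\operatorname{Var}\Phi=\mathcal E(u)\le C\Gamma.$$

Let $S_t=\langle G,\partial H_t(\psi_t)\rangle$. Applying (2.4) with the independent increment $\psi_t-\psi_\tau$ held fixed gives $\operatorname{Cov}(\Phi,S_t)=\mathbb E\langle u,J_tG\rangle$. On the other hand, integration by parts gives
$$\operatorname{Cov}(\langle h,\psi_t\rangle,S_t)=\langle h,G\rangle,\qquad\mathbb E[\langle h,\psi_t-\psi_\tau\rangle S_t]=\mathbb E\langle h,J_tG\rangle/t'.$$
The last term is $o(\Gamma)$, because $|\langle h,J_tG\rangle|\le\sqrt t\,\|h\|\langle G,J_tG\rangle^{1/2}$ by (2.1). So for each fixed $t$,
$$\mathbb E\langle\nabla u,j_t\rangle=\|\nabla G\|^2+o(\Gamma).\tag{4.3}$$

Fix $m$, and choose $t_1>\dots>t_m$ successively. Take $t_1$ so small that $\alpha_{t_1}-\alpha\le1/m$, and put $Y_k=(j_{t_k}-\alpha_{t_k}\nabla G)/\gamma$. By (4.2), we can choose each $t_l$ so small that $\|\mathbb E[Y_k\mid\mathcal F_{t_l}]\|_2\le1/m$ for all $k<l$. Since $Y_l$ is $\mathcal F_{t_l}$-measurable, $|\overline{\mathbb E}\,Y_kY_l|\le C/m$.

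The average of the $Y_k$ thus has $\|\cdot\|_2$-norm at most $Cm^{-1/2}$, and its $\|\cdot\|_8$-norm is bounded. By interpolation, $\bar j=m^{-1}\sum_kj_{t_k}$ satisfies
$$\|(\bar j-\alpha\nabla G)/\gamma\|_4\le Cm^{-1/6}.$$
Average (4.3) over $t_1,\dots,t_m$ and apply (3.4):
$$\big|\,\|\nabla G\|^2-\alpha\operatorname{Var}\Phi\,\big|\le C\mathcal E(u)^{1/2}\Big(\mathbb E\sum_ew_e(\bar j-\alpha\nabla G)(e)^2\Big)^{1/2}+o(\Gamma)\le Cm^{-1/6}\Gamma+o(\Gamma).$$
Let $m\to\infty$. The choice $G=G_0(\cdot/N)$ shows that $\alpha>0$, and the proposition follows. ∎

We define
$$g=\frac1{2\pi\alpha}.\tag{4.4}$$
By Corollary 3.5, the tilts by $s\langle\nabla G,\nabla\phi\rangle$ with $0\le s\le1$ are admissible. Integrating Proposition 4.4 twice in $s$ gives
$$\log\mathbb E_\mu e^{\langle\nabla G,\nabla\phi\rangle}=\pi g\|\nabla G\|^2+o(\Gamma).\tag{4.5}$$

## 5. Pointwise distribution

### 5.1. Square averages

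Let $\phi_r(x)$ be the average of $\phi$ over $Q_r(x)$. Then $\phi_r(x)=\langle\nabla G,\nabla\phi\rangle$, where $G=G_{x,r}$ is the average of the Dirichlet Green's function of $D$ over $Q_r(x)$. The standard estimates for the Green's function, together with odd reflection in the sides of the box, give
$$|\nabla G(y)|\le\frac C{r+|y-x|},\qquad|\nabla\nabla G(y)|\le\frac{C\log r}{(r+|y-x|)^2},\qquad2\pi\|\nabla G\|^2\le\log\frac Nr+C.$$
For $x,x'\in Q_{N/2}(0)$ and $r,r'\le N/4$, they also give
$$2\pi\langle\nabla G_{x,r},\nabla G_{x',r'}\rangle=\log\frac N{r\vee r'\vee|x-x'|}+O(1).$$

Take $\gamma$ to be a finite sum of functions $C/(r+|\cdot-x_i|)$. By (4.5), for any fixed number of points $x_i\in Q_{N/2}(0)$, radii $r_i\in[N^\varepsilon,N/4]$ and bounded coefficients $\lambda_i$,
$$\log\mathbb E\exp\sum_i\lambda_i\phi_{r_i}(x_i)=\frac g2\sum_{i,k}\lambda_i\lambda_k\log\frac N{r_i\vee r_k\vee|x_i-x_k|}+o(\log N),\tag{5.1}$$
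uniformly in these data.

We also use the following elementary fact. For $r<R$ there is a flow $f$ supported in $Q_R(x)$ such that
$$\phi_r(x)-\phi_R(x)=\langle f,\nabla\phi\rangle,\qquad|f(y)|\le\frac C{r+|y-x|}.\tag{5.2}$$
It is obtained by adding flows between consecutive dyadic scales.

### 5.2. Proof of the upper bound

*Proof of Theorem 1.3.* Let $r_1=\exp((\log\log N)^2)$ and $r_2=(\log N)^{1/3}$. Put $X=\phi_{r_1}(x)$ and $Y=\phi(x)-X$. We first show that
$$\log\mathbb E_\mu e^{s'Y}\le C(\log N)^{2/3}\qquad\text{for each }0<s'<4\beta.\tag{5.3}$$

Write $\phi(x)-\phi_{r_2}(x)=\langle f,\nabla\phi\rangle$, where $f$ is the electrical flow in $S=Q_{r_2}(x)$ between $x$ and the uniform measure on $S$. We claim that $|f|\le\frac14$. The potential of $f$ is invariant under the rotations about $x$. So an edge and its three rotations leave the same superlevel set of the potential, and the total current out of such a set is at most one. This proves the claim.

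For $s''<4\beta$, it follows that $s''\langle f,\nabla\phi\rangle\le(1-\lambda)H_S+C|S|$ for some $\lambda\in(0,1)$. By Lemma 2.1, the exponential of this variable has mean at most $e^{Cr_2^2}$.

For $\phi_{r_2}(x)-\phi_{r_1}(x)$, apply (5.2) and Corollary 3.5 at the scale $r_2$, with
$$\gamma=\frac C{(r_2+|\cdot-x|)(1+|\cdot-x|/r_1)}.$$
Here $\Gamma=O(\log r_1)=r_2^{o(1)}$. So every fixed exponential moment of this difference is $e^{O(\log r_1)}$. Hölder's inequality gives (5.3).

A second use of Hölder's inequality, to separate $X$ from $Y$, would lose the constant. Instead we consider
$$\nu_\lambda\propto e^{sY+\lambda X}\mu,\qquad0\le\lambda\le s.$$
Work at the scale $r_1$ with $\gamma=C/(r_1+|\cdot-x|)$, so that $\Gamma\asymp\log N=r_1^{o(1)}$. The external fields of these measures are bounded in $\ell^1$. By (5.3), Corollary 3.5 and Hölder's inequality, the measures are admissible with $K=C\log N$. Proposition 4.4 then gives, uniformly in $\lambda$,
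$$\operatorname{Var}_{\nu_\lambda}X\le(g+o(1))\log N.$$

By (5.3) with some $s'>s$, the entropy of $\nu_0$ relative to $\mu$ is $o(\log N)$. For each small $\varepsilon>0$, the entropy inequality and Corollary 3.5 give
$$\mathbb E_{\nu_0}X\le\varepsilon^{-1}\big(o(\log N)+C\varepsilon^2\log N\big).$$
So $\mathbb E_{\nu_0}X\le o(\log N)$. Finally,
$$\log\mathbb E_\mu e^{s\phi(x)}=\log\mathbb E_\mu e^{sY}+s\,\mathbb E_{\nu_0}X+\int_0^s(s-\lambda)\operatorname{Var}_{\nu_\lambda}X\,d\lambda\le\Big(\frac{gs^2}2+o(1)\Big)\log N.$$
The tail bound follows from Chebyshev's inequality. ∎

Summing over $x$ gives the upper bounds in Theorems 1.1 and 1.2. It also shows that $\max\phi/\log N$ has uniformly exponential upper tails.

## 6. Proof of the lower bound

### 6.1. Second moment argument

Fix $0<a<2\sqrt g$ and a small $\varepsilon>0$. Put
$$\zeta=\frac{a^2}{2g}<2,\qquad R=N^{1-\varepsilon},\qquad r=N^\varepsilon,\qquad n=R/r.$$
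For a square $Q\subset Q_{N/2}(0)$ of side $R$, let $Z_Q(\phi)$ be the $\lceil R^2n^{-\zeta-\varepsilon}\rceil$-th largest value of $\phi_r(x)-\phi_R(x)$ over $x\in Q$.

**Lemma 6.1.** *Uniformly in $Q$, $\mathbb P(Z_Q(\phi)\ge a\log n)\ge N^{-o(1)}$.*

*Proof.* Fix $m$. Let $R_k=Rn^{-k/m}$ and $U_k(x)=\phi_{R_k}(x)-\phi_{R_{k-1}}(x)$. Let $E_x$ be the event that $U_k(x)\ge(a/m)\log n$ for all $1\le k\le m$, and let $\mathcal N=\sum_{x\in Q}1_{E_x}$.

By (5.1), up to a factor $N^{o(1)}$, the joint Laplace transform of the $U_k(x)$ is that of independent centered Gaussians of variance $(g/m)\log n$. The Gärtner–Ellis theorem gives $\mathbb P(E_x)=n^{-\zeta+o(1)}$.

If $R_k\le|x-y|\le R_{k-1}$, the same description holds for the $2m-k$ variables
$$U_1(x),\dots,U_m(x),\ U_{k+1}(y),\dots,U_m(y).$$
Chebyshev's inequality gives $\mathbb P(E_x\cap E_y)\le n^{-\zeta(2-k/m)+o(1)}$. For $|x-y|<r$ we use the bound $\mathbb P(E_x)$. Summing over pairs,
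$$\frac{\mathbb E\mathcal N^2}{(\mathbb E\mathcal N)^2}\le n^{o(1)}\Big(n^{\zeta-2}+\sum_{k=1}^mn^{-2(k-1)/m+\zeta k/m}\Big)\le n^{2/m+o(1)}.$$
Apply the Paley–Zygmund inequality, and note that $m$ is arbitrary. ∎

### 6.2. Bootstrapping

Take of the order of $N^{2\varepsilon}$ disjoint squares $Q$ as above, and set
$$\Phi_Q=\min\big(1,(Z_Q(\psi_\tau)-a\log n+2)_+\big).$$
Outside an event of superpolynomially small probability, $|Z_Q(\psi_\tau)-Z_Q(\phi)|\le1$ for all $Q$. So $\mathbb E\Phi_Q\ge N^{-o(1)}$ by Lemma 6.1.

Almost everywhere, $\partial\Phi_Q=\nabla^*j_Q$, where $j_Q$ is either zero or one of the flows (5.2). Thus $\|j_Q\|^2\le C\log N$, and the supports of the $j_Q$ have bounded overlap. Apply Proposition 3.4 to $\mu$ with $\gamma\equiv1/N$ and scale $N$. The moment bounds give $\mathbb E\max_ew_e=N^{o(1)}$, so
$$\operatorname{Var}\sum_Q\Phi_Q\le N^{2\varepsilon+o(1)},\qquad\mathbb E\sum_Q\Phi_Q\ge N^{2\varepsilon-o(1)}.$$
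With probability tending to one, $\Phi_Q>0$ for at least $N^{2\varepsilon-o(1)}$ squares.

By (5.1) and a union bound, with probability tending to one we also have $\phi_R\ge-3\sqrt{g\varepsilon}\log N$ throughout $Q_{N/2}(0)$. Hence
$$\#\big\{x\in Q_{N/2}(0):\phi_r(x)\ge(a-C\sqrt\varepsilon)\log N\big\}\ge N^{2-\zeta-2\varepsilon}\tag{6.1}$$
with probability tending to one.

### 6.3. High points

Let $\phi_-(y)$ be the minimum of $\phi$ over the four neighbors of $y$. By Lemma 2.1 and a union bound, with high probability the average of $|\nabla\phi|$ over every square $Q_{r+1}(x)$ is bounded by a constant. In that case each $Q_r(x)$ contains a site $y$ with $\phi_-(y)\ge\phi_r(x)-C$. A site $y$ belongs to at most $CN^{2\varepsilon}$ such squares.

Let $0<a_0<2\sqrt g$ and $\delta>0$. Apply (6.1) with $a$ slightly larger than $a_0$ and with $\varepsilon$ small. With probability tending to one, one of the two parity classes of $D$ contains at least
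$$N^{2-a_0^2/(2g)-\delta}\tag{6.2}$$
sites $y$ with $\phi_-(y)\ge a_0\log N$.

*Proof of Theorems 1.1 and 1.2.* Let $0<a<M$ and $a_0=\min(a,4\beta g)$. Then $a_0<2\sqrt g$ and
$$I(a)=\frac{a_0^2}{2g}+4\beta(a-a_0),$$
where the last term is zero if $a=a_0$.

For each parity class, the count in (6.2) is determined by the heights on the other class. Given those heights, the $\phi(y)$ are independent. By monotonicity, each $\phi(y)$ stochastically dominates $\phi_-(y)+\xi$, where $\xi$ has density proportional to $e^{-4V}$. We have $\mathbb P(\xi\ge0)=\frac12$. If $\beta<\infty$, then $V(\eta)\le\beta|\eta|$, and so $\mathbb P(\xi\ge u)\ge ce^{-4\beta u}$ for $u\ge0$.

On the event (6.2), the number of sites with $\phi\ge a\log N$ therefore dominates a binomial variable of mean at least $cN^{2-I(a)-\delta}$. Since $I(a)<2$ and $\delta$ is arbitrary, this gives the lower bound in Theorem 1.2.

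Letting $a\uparrow M$ gives the lower bound in Theorem 1.1, in probability. Convergence in $L^p$ follows from the tail bound of Section 5.2, applied to $\phi$ and to $-\phi$. ∎

### 6.4. The solid-on-solid model

*Proof of Theorem 1.4.* We use the Gaussian mixture representation, as in [2]:
$$\sqrt{2\pi}\,e^{-|\eta|}=\int_0^\infty v^{-1/2}e^{-\eta^2/(2v)-v/2}\,dv.$$
It attaches a variable $v_e$ to each edge, with $\mathbb E[v_e\mid\phi]=1+|\nabla\phi(e)|$. Given these variables, $\phi$ is a centered Gaussian field with conductances $1/v_e$. Therefore
$$\operatorname{Var}\langle\nabla G,\nabla\phi\rangle\le\sum_e\big(1+\mathbb E|\nabla\phi(e)|\big)(\nabla G(e))^2.\tag{6.3}$$

Since $H$ is homogeneous of degree one, $\mathbb EH=|D|$. The number of edges touching $D$ is $2|D|+O(N)$. By Lemma 4.1 and the moment bounds on $\nabla\phi$, the expectations $\mathbb E|\nabla\phi(e)|$ converge, in mean over the edges, to a single constant. That constant must be $\frac12$.

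Take $G=G_0(\cdot/N)$ in (6.3) and use Proposition 4.4. This gives $1/\alpha\le3/2$, and so $g\le3/(4\pi)$ by (4.4). ∎
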